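\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\rz}{\mathbb{R}}
\newcommand{\cz}{\mathbb{C}}
\newcommand{\dz}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Absence of excited bound states]
{Absence of excited bound states for the Pauli--Fierz operator
of atoms and molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider any number of electrons with spin, bound by an external
potential and coupled to the quantized radiation field without infrared
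cutoff. For every value $\alpha>0$ of the fine structure constant we show
that the spectrum between the ground state energy and the ionization
threshold is purely absolutely continuous. In particular, no excited level
below that threshold is stable. No Fermi golden rule condition is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Much is known about the lowest level of a system of electrons coupled to
the quantized radiation field. A ground state exists, for all values of
the fine structure constant $\alpha$, when the bottom of the spectrum lies
below the ionization threshold \cite{GLL01}, and this condition holds for
neutral atoms and molecules \cite{LL03}. For one electron in a short--range
potential $\lambda V$, the field lowers the value of $\lambda$ at which
binding begins \cite{CVV03,KM13}. Benguria and Vugalter \cite{BV04} proved
that this {\it binding threshold} tends, as $\alpha\to0$, to the one of the
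Schr\"odinger operator
\begin{equation}
h=-\Delta+\lambda V
\end{equation}
(see \cite{BLV05} for an estimate of the shift). In this sense $h$
describes the onset of binding correctly.

The operator $h$ has infinitely many further thresholds, at which excited
levels appear. Physics predicts that none of these levels survives the
coupling to the field, since an excited atom eventually radiates. Bach,
Fr\"ohlich and Sigal \cite{BFS98,BFS99}, and the same authors with Soffer
\cite{BFSS99}, proved this for small $\alpha$ under a Fermi golden rule
condition, away from the ground state energy and from the ionization
threshold. A neighborhood of the ground state energy was treated, again for
small $\alpha$, in \cite{FGS08}. These methods need $\alpha$ to be smaller
the closer one gets to the ionization threshold. Moreover, the golden rule
condition fails at leading order for metastable levels, such as the $2s$
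level of hydrogen or the lowest triplet of helium. At arbitrary coupling the
prediction is known for the solvable harmonic oscillator in the dipole
approximation \cite{Ar83}. For confined particles coupled linearly to a
massless field, Georgescu, G\'erard and M{\o}ller \cite{GGM04} exclude
singular continuous spectrum at arbitrary coupling, but not excited
eigenvalues. For electrons with spin the problem has, as far as we know,
remained open at every fixed $\alpha>0$, even for hydrogen. We solve it here
for all atoms and molecules.

Let
\begin{equation}
H=T+V
\end{equation}
be the Pauli--Fierz operator of $N$ electrons with spin, let $E$ be the
bottom of its spectrum, and let $\Sigma$ be its ionization threshold. We
prove that for every $\alpha>0$
$$
\mbox{the spectrum of $H$ in $(E,\Sigma)$ is purely absolutely continuous.}
$$

The proof does not compute a decay rate. An eigenvector with eigenvalue
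$E_1>E$ would have vanishing amplitude for the emission of two soft photons.
At fixed total frequency this amplitude is analytic in the frequency of one
of the photons. We continue it to the region where one photon is absorbed
and the other is emitted, and we let both momenta tend to infinity. This is
possible because the ultraviolet cutoff factors out. In the limit, the pair
of photons acts on the electrons like an external Zeeman field, so such a
field cannot induce a transition to lower energy. The argument can be
repeated in the presence of the fields already obtained, and hence the
conclusion holds to all orders. The eigenvector therefore lies in a subspace
on which $H\ge E_1$ and which is invariant under $H$ and all Zeeman fields.
We show that no proper subspace of this kind exists.

Several ingredients are borrowed. It is a basic fact of scattering theory
that bound states contain no asymptotic photons (see \cite{DG99}). The
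continuation from emission to absorption is the crossing symmetry of
dispersion theory \cite{GGT54}. Recovering a local interaction from a high
energy limit is a standard idea of inverse scattering (see \cite{EW95}). To
exclude singular continuous spectrum we use Kato's smoothness argument
\cite{Ka66}, the infrared bound of \cite{BFS99,GLL01}, and a compactness
argument in the spirit of \cite{Ge00}.

\section{Statement of the problem}

We use the units and the normalization of \cite{BV04}, with $g=1$. The
Hilbert space is
$$
\cH=\Big(\bigwedge^N L^2(\rz^3;\cz^2)\Big)\otimes\cF,
$$
where $\cF$ is the Fock space over $L^2(\rz^3\times\{1,2\})$. With
$p_j=-i\nabla_{x_j}$ and $v_j=p_j+\sqrt\alpha A(x_j)$, put
\begin{equation}
H=T+V,\qquad
T=\sum_{j=1}^N\big(v_j^2+\sqrt\alpha\,\sigma_j\cdot B(x_j)\big)+H_f .
\label{eq:H}
\end{equation}
Here $\sigma_j$ is the vector of Pauli matrices of the $j$-th electron,
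$B=\nabla\times A$, and
\begin{gather*}
A(y)=\sum_{\mu=1,2}\int\frac{\tilde\chi(|k|)}{2\pi|k|^{1/2}}\,
\mathbf e_\mu(k)\big[a_\mu(k)e^{ik\cdot y}+a_\mu^*(k)e^{-ik\cdot y}\big]\,dk,\\
H_f=\sum_{\mu=1,2}\int|k|\,a_\mu^*(k)a_\mu(k)\,dk .
\end{gather*}
The real vectors $\mathbf e_1(k),\mathbf e_2(k),k/|k|$ are orthonormal. The
cutoff $\tilde\chi$ is a real Lipschitz function on $[0,\infty)$ with compact
support, and $\tilde\chi(0)\ne0$. The last condition says that there is no
infrared cutoff.

The potential $V$ is a real, permutation symmetric function of
$x=(x_1,\dots,x_N)$ which is infinitesimally operator bounded with respect
to $-\Delta$. This includes the Coulomb potential of any molecule with fixed
nuclei, with the repulsion between the electrons. We write
$E=\inf\sigma(H)$ and define the {\it ionization threshold} by
\begin{equation}
\Sigma=\lim_{R\to\infty}\inf\big\{(\psi,H\psi):\ \psi\in D(H),\ \|\psi\|=1,\
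\psi=0\mbox{ for }|x|<R\big\}.
\label{eq:Sigma}
\end{equation}
Scalar products are antilinear in the first argument.

The proof uses two known facts, both valid for all $\alpha$. First, $H$ is
self--adjoint and bounded below on $D(-\Delta+H_f)$, with or without the
antisymmetry requirement \cite{Hi02,HH08}. Second, by \cite{Gr04},
\begin{equation}
\|e^{\beta|x|}\mathbf 1(H\le E_1)\|<\infty
\qquad\mbox{if }E_1+\beta^2<\Sigma .
\label{eq:Gr}
\end{equation}
Our result is the following.

\begin{theorem}\label{thm}
Let $N\ge1$ and $\alpha>0$ be arbitrary, and suppose that $E<\Sigma$. Then
$H$ has no eigenvalue in $(E,\Sigma)$ and no singular continuous spectrum in
$(-\infty,\Sigma)$. The space $\ker(H-E)$ is finite dimensional.
\end{theorem}

By the Riemann--Lebesgue lemma, a state with energy below $\Sigma$ which is
orthogonal to the ground states converges weakly to zero under the time
evolution.

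For one electron and a bounded potential vanishing at infinity, translation
invariance of $T$ shows that $\Sigma$ is the self--energy
$E_0=\inf\sigma(T)$. This gives a counterpart to the theorem of \cite{BV04}.

\begin{corollary}
Let $N=1$, and let $V$ be bounded and vanish at infinity. For all $\alpha>0$
and all $\lambda$, the operator $T+\lambda V$ has no eigenvalue below $E_0$
other than the bottom of its spectrum.
\end{corollary}

Thus the first binding threshold is continuous at $\alpha=0$, while the
threshold for a second level is infinite for every $\alpha>0$.

The Lipschitz condition on $\tilde\chi$ enters only in
Subsection~\ref{sec:sc}, so the absence of excited eigenvalues also holds for
a sharp cutoff. We make no claim about the spectrum above $\Sigma$, and we
obtain no estimate of lifetimes.

\section{Proof of the Theorem}

\subsection{Preliminaries}

Photons with $\tilde\chi(|k|)=0$ are free, and on the subspace where at least
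one of them is present $H$ has absolutely continuous spectrum. We discard
them, which changes neither $E$ nor $\Sigma$. From now on $\cF$ is the Fock
space over the modes for which
$$
\gamma(k)=\frac{\sqrt\alpha\,\tilde\chi(|k|)}{2\pi|k|^{1/2}}\ne0 .
$$
Fix $k_0>0$ such that $\tilde\chi$ has no zero in $[0,k_0]$. Fix also
$E_1\in(E,\Sigma)$ and $\beta>0$ with $E_1+\beta^2<\Sigma$, and put
$L=H-E_1$. In Subsections \ref{sec:small}--\ref{sec:irr} we show that $E_1$
is not an eigenvalue. Throughout, $C$ is a constant which may change from
line to line.

Let $H_0=-\Delta+H_f$, $\cD=D(H_0)$ and $\cQ=D(H_0^{1/2})$, with their graph
norms. The norm of $\cD$ is equivalent to the graph norm of $H$. With
$\langle x\rangle=(1+|x|^2)^{1/2}$, let $\cH_\beta,\cQ_\beta,\cD_\beta$ be
the images of $\cH,\cQ,\cD$ under $e^{-\beta\langle x\rangle}$, with the
transported norms. When an operator acts on a single electron, we use the
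same symbols for the spaces without antisymmetry. By the usual bounds on
creation and annihilation operators, the components of $v_j$ are bounded
from $\cD_\beta$ to $\cQ_\beta$ and from $\cQ_\beta$ to $\cH_\beta$, and $H$
is bounded from $\cD_\beta$ to $\cH_\beta$. The same holds without weights.

\begin{lemma}\label{lem:decay}
Let $z$ vary in a bounded subset of $\{\re z\le E_1\}$. If $w\in\cD$ and
$f=(H-z)w\in\cH_\beta$, then
$\|w\|_{\cD_\beta}\le C(\|w\|+\|f\|_{\cH_\beta})$.
\end{lemma}

\begin{proof}
Put $G=\beta\langle x\rangle/(1+\epsilon\langle x\rangle)$ and $F=\eta e^G$,
where $\eta$ is smooth and radial, vanishes for $|x|\le R$, and equals $1$
for $|x|\ge2R$. We have $|\nabla F|^2\le\beta^2F^2+C_R$ and
$$
\re(Fw,Ff)=(Fw,(H-\re z)Fw)-\||\nabla F|w\|^2 .
$$
For large $R$, (\ref{eq:Sigma}) then gives
$\|e^Gw\|\le C(\|w\|+\|f\|_{\cH_\beta})$ uniformly in $\epsilon\in(0,1)$.
Next, $(H-z)e^Gw=e^Gf+[H,e^G]e^{-G}\,e^Gw$. The operator $[H,e^G]e^{-G}$ is
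of first order in the $v_j$, with uniformly bounded coefficients, so it is
infinitesimally $H$--bounded. This bounds $\|e^Gw\|_{\cD}$, and we let
$\epsilon\to0$.
\end{proof}

We shall deal with functions that are holomorphic on both sides of the real
axis. Such a function is called {\it regular} on an open set
$\Omega\subset\rz$ if it extends holomorphically to a complex neighborhood
of $\Omega$. The next lemma expresses regularity by linear conditions.

\begin{lemma}\label{lem:mom}
Let $\dz$ be the closed disc with center $\nu_*\in\rz$ and radius $\rho$.
Let $u$ take values in a Banach space and be holomorphic at the nonreal
points of a neighborhood of $\dz$, with $\|u(\nu)\|\le C_0|\im\nu|^{-d}$ on
$\partial\dz$ for some integer $d\ge1$. Put
$\varpi(\nu)=(\rho^2-(\nu-\nu_*)^2)^d$. If $u$ is regular near $\dz\cap\rz$,
then its {\rm moments}
$$
\oint_{\partial\dz}\varpi(\nu)\,\nu^l\,u(\nu)\,d\nu,\qquad l=0,1,2,\dots,
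$$
vanish. Conversely, if they vanish, then $u$ is regular on
$(\nu_*-\rho,\nu_*+\rho)$, the function $\varpi u$ is given inside $\dz$ by
its Cauchy integral, and $\|u(\nu_*)\|\le C_0(2/\rho)^d$.
\end{lemma}

\begin{proof}
On $\partial\dz$ we have $|\varpi(\nu)|=(2\rho|\im\nu|)^d$, so $\varpi u$ is
bounded there. The first claim is Cauchy's theorem. If the moments vanish,
the Cauchy integral of $\varpi u$ vanishes outside $\dz$. Its jump at the
nonreal points of the circle is $\varpi u$. Hence inside $\dz$ it is a
holomorphic function that agrees with $\varpi u$ on both open half discs.
\end{proof}

If $u$ depends continuously or analytically on a parameter, with locally
uniform $C_0$, then so do its moments and, when they vanish, its extension.

We now introduce the external Zeeman fields
\begin{equation}
U(b,q)=\sum_{j=1}^N(\sigma_j\cdot b)\,e^{-iq\cdot x_j},\qquad b,q\in\rz^3 .
\label{eq:U}
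\end{equation}
They are bounded on all the spaces above. A {\it drive} is a finite, possibly
empty, list of pairs $(U_i,\nu_i)$, $1\le i\le r$, where $U_i$ is of the form
(\ref{eq:U}) and $\nu_i>0$. To a drive we associate the operator $K$, acting
on families $\Psi=(\Psi_I)_{I\subset\{1,\dots,r\}}$ of vectors by
\begin{equation}
(K\Psi)_I=(L+\nu_I)\Psi_I+\sum_{i\in I}U_i\Psi_{I\setminus\{i\}},
\qquad \nu_I=\sum_{i\in I}\nu_i .
\label{eq:K}
\end{equation}
We keep the symbols $\cH,\cD,\dots$ for the corresponding spaces of families.
A {\it solution} is a family $\Psi\in\cD$ with $K\Psi=0$. It describes the
multilinear response of an eigenvector to the perturbations
$e^{i\nu_it}U_i$, each of which removes the energy $\nu_i$.

The operator $K$ is triangular with self--adjoint diagonal, so
\begin{equation}
\|(K+\omega)^{-1}\|\le C\big(|\im\omega|^{-1}+|\im\omega|^{-r-1}\big).
\label{eq:res}
\end{equation}
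We always use Lemma \ref{lem:mom} with $d=r+1$. Applying Lemma
\ref{lem:decay} to one component after another, we get, for bounded $\omega$
with $\re\omega\ge0$,
\begin{equation}
\|w\|_{\cD_\beta}\le C\big(\|w\|+\|(K+\omega)w\|_{\cH_\beta}\big).
\label{eq:wres}
\end{equation}
Both bounds also hold for $K^*$. In particular, every solution lies in
$\cD_\beta$.

If $(K+\nu)^{-1}S(\nu)$ is regular and $S$ is holomorphic, then the
extension $u$ satisfies $(K+\nu)u(\nu)=S(\nu)$ also for real $\nu$, and it is
holomorphic with values in $\cD$. The following is a converse.

\begin{lemma}\label{lem:ae}
Let $S$ be an $\cH$--valued holomorphic function near an open interval
$\Omega$. Suppose that $(K+\nu)w(\nu)=S(\nu)$ for almost every
$\nu\in\Omega$, where $w\in L^1_{\rm loc}(\Omega;\cH)$. Then
$(K+\nu)^{-1}S(\nu)$ is regular on $\Omega$, and it equals $w$ there almost
everywhere.
\end{lemma}

\begin{proof}
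By induction over the components it suffices to treat a self--adjoint $K$.
For real $\eta\to0$,
$$
(K+\nu+i\eta)^{-1}S(\nu+i\eta)
=w(\nu)+i\eta(K+\nu+i\eta)^{-1}\big(S'(\nu)-w(\nu)\big)+O(\eta).
$$
The contractions $\eta(K+\nu+i\eta)^{-1}$ tend strongly to zero unless $-\nu$
is one of the countably many eigenvalues of $K$. Hence both boundary values
exist in $L^1_{\rm loc}$ and equal $w$. Morera's theorem applies.
\end{proof}

Finally, we call $U=U(b,q)$ {\it inactive below $a$} if, for every drive and
every solution $\Psi$, the function $\nu\mapsto(K+\nu)^{-1}U\Psi$ is regular
on $(0,a)$. For fixed $q$ this is a linear condition on $b$. Our first aim is
to show that every $U(b,q)$ is inactive below every $a$.

\subsection{Small photon momenta}\label{sec:small}

Fix a drive and a solution $\Psi$. For a unit vector $n$, a real vector
$\ve\perp n$, and $\omega\in\cz$ with $|\im\omega|<\beta$, put
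\begin{equation}
\begin{gathered}
J(\omega)=J(\omega;n,\ve)=\sum_{j=1}^Ne^{-i\omega n\cdot x_j}(c_j+\omega s_j),\\
c_j=2\ve\cdot v_j,\qquad s_j=-i\sigma_j\cdot(n\times\ve).
\end{gathered}
\label{eq:J}
\end{equation}
This is a holomorphic family of bounded operators from $\cD_\beta$ to $\cH$,
and it does not involve the value of the cutoff at $\omega$. Its formal
adjoint is $J(\omega)^*=J(-\bar\omega)$. For real $\omega$ it is bounded from
$\cD$ to $\cH$. For $k=\omega n$ with $\omega>0$ and $\gamma(k)\ne0$, let
$$
\hat a(k,\ve)=\gamma(k)^{-1}\sum_\mu(\ve\cdot\mathbf e_\mu(k))\,a_\mu(k).
$$
The canonical commutation relations give
\begin{equation}
\begin{gathered}
{}[\hat a(k,\ve),H]=\omega\,\hat a(k,\ve)+J(\omega;n,\ve),\\
[\hat a(k',\ve'),J(\omega;n,\ve)]=2\,\ve\cdot\ve'\sum_je^{-i(k+k')\cdot x_j}.
\end{gathered}
\label{eq:comm}
\end{equation}

Consider two photons, and write $\hat a_i=\hat a(\omega_in_i,\ve_i)$ and
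$J_i(\omega)=J(\omega;n_i,\ve_i)$ for $i=1,2$. Since $\Psi\in D(H_f)$, the
vectors $\hat a_i\Psi$ and $\hat a_1\hat a_2\Psi$ are locally square
integrable functions of the momenta in the region $0<\omega_i<k_0$. For
almost all such momenta they lie in $\cD$ and obey the pull--through formulas
\begin{align}
(K+\omega_i)\,\hat a_i\Psi&=-J_i(\omega_i)\Psi,\label{eq:pt1}\\
(K+\omega_1+\omega_2)\,\hat a_1\hat a_2\Psi
&=-J_1(\omega_1)\hat a_2\Psi-J_2(\omega_2)\hat a_1\Psi
\qquad\mbox{if }\ve_1\perp\ve_2 .\label{eq:pt2}
\end{align}
To see this, test $K\Psi=0$ against $a^*(f_1)\Phi$ and
$a^*(f_1)a^*(f_2)\Phi$. Here the $f_i$ are bounded with compact support, and
$\Phi$ runs through a countable core of $H_0$ whose elements are smooth and
compactly supported in $x$ and contain finitely many photons. Then use
(\ref{eq:comm}) and the fact that the $U_i$ commute with photon operators.

Define
$$
u_i(\omega)=(K+\omega)^{-1}J_i(\omega)\Psi,\qquad 0<|\im\omega|<\beta .
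$$
By (\ref{eq:pt1}) and Lemma \ref{lem:ae}, for almost every $n_i$ the function
$u_i$ is regular on $(0,k_0)$ and equals $-\hat a_i\Psi$ there almost
everywhere. Its moments are continuous in $(n_i,\ve_i)$. So $u_i$ is regular
on $(0,k_0)$ for all $(n_i,\ve_i)$, and the extension is continuous in these
parameters. By (\ref{eq:wres}), $u_i(\omega)\in\cD_\beta$ for
$0<\omega<k_0$.

From now on $n_1\ne\pm n_2$, the polarization $\ve_1$ is a unit vector normal
to both $n_1$ and $n_2$, and $\ve_2=n_2\times\ve_1$. For $\Phi\in\cD_\beta$
we define the two--photon amplitude
\begin{equation}
\mathcal S(\Phi;\nu,\zeta)=\big(J_2(\nu-\zeta)^*\Phi,\,u_1(\zeta)\big)
+\big(J_1(\zeta)^*\Phi,\,u_2(\nu-\zeta)\big).
\label{eq:S}
\end{equation}
Let $\delta=\beta/2$. Take any $\nu_*\in(0,k_0)$ and a disc $\dz$ around it,
with radius $\rho<\min(\nu_*/4,\,k_0-\nu_*,\,\delta/2)$. For
$\xi\in\cH_\beta$ put $\Phi(\nu)=(K^*+\bar\nu)^{-1}\xi$. By (\ref{eq:res})
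and (\ref{eq:wres}),
\begin{equation}
\|\Phi(\nu)\|_{\cD_\beta}\le C|\im\nu|^{-r-1},\qquad\nu\in\dz\setminus\rz .
\label{eq:Phi}
\end{equation}

\begin{lemma}\label{lem:cross}
For every $\kappa\ge\nu_*/2$, all moments on $\dz$ of the function
$\nu\mapsto\mathcal S(\Phi(\nu);\nu,\kappa+i\delta)$ vanish.
\end{lemma}

\begin{proof}
First let $\zeta$ be real and close to $\nu_*/2$. Then
$$
S(\nu)=J_2(\nu-\zeta)u_1(\zeta)+J_1(\zeta)u_2(\nu-\zeta)
$$
is $\cH$--valued and holomorphic near $\dz$, and
$\mathcal S(\Phi(\nu);\nu,\zeta)=(\xi,(K+\nu)^{-1}S(\nu))$. By
(\ref{eq:pt2}) and Fubini's theorem, for almost all $(n_1,n_2,\zeta)$ the
hypothesis of Lemma \ref{lem:ae} holds with $w=\hat a_1\hat a_2\Psi$,
$\omega_1=\zeta$, $\omega_2=\nu-\zeta$. Thus the moments vanish for almost
all such $(n_1,n_2,\zeta)$, and by continuity for all.

Now move $\zeta$ vertically from $\nu_*/2$ to $\nu_*/2+i\delta$, and then
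horizontally to $\kappa+i\delta$. Along this path, for all $\nu\in\dz$, both
$\zeta$ and $\nu-\zeta$ stay in the set
$\{0<|\im\omega|<\beta\}\cup(0,k_0)$, where $u_1$ and $u_2$ are holomorphic.
By (\ref{eq:Phi}) the moments are holomorphic in $\zeta$ near the path.
Hence they vanish along it.
\end{proof}

\subsection{Large photon momenta}\label{sec:large}

Fix orthogonal unit vectors $n_2,\ve_2$, let $\ve_1=\ve_2\times n_2$, and fix
$\theta>0$. For large $\kappa$ choose
$$
n_1=(1-\theta^2/\kappa^2)^{1/2}\,n_2+(\theta/\kappa)\,\ve_2,\qquad
\omega_1=\zeta=\kappa+i\delta,\qquad\omega_2=\nu-\zeta .
$$
These data satisfy the conventions of Subsection \ref{sec:small}. As
$\kappa\to\infty$ the total momentum converges:
$$
q_\kappa=\omega_1n_1+\omega_2n_2\longrightarrow q=\nu n_2+\theta\ve_2 .
$$
Put
\begin{equation}
W(n,q)=\sum_{j=1}^Ne^{-iq\cdot x_j}\,\sigma_j\cdot(n+q-2v_j).
\label{eq:W}
\end{equation}

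\begin{lemma}\label{lem:limit}
For $\nu\in\dz$ and $\Phi\in\cD_\beta$,
$$
\lim_{\kappa\to\infty}\kappa\,\mathcal S(\Phi;\nu,\kappa+i\delta)
=2i\,\big(\Phi,W(n_2,\nu n_2+\theta\ve_2)\Psi\big).
$$
Moreover,
$\kappa|\mathcal S(\Phi;\nu,\kappa+i\delta)|\le C\|\Phi\|_{\cD_\beta}$ for
large $\kappa$, uniformly in $\nu\in\dz$.
\end{lemma}

\begin{proof}
We work in the space without antisymmetry. Let $R=(K+z)^{-1}$, where
$|z|\le2\kappa$ and $|\im z|\ge\delta/2$, so that $\|R\|\le C$. Let
$\phi_j=e^{-i\omega n\cdot x_j}$, where $\kappa/2\le|\omega|\le2\kappa$ and
$|\im\omega|<\beta$. Then $\phi_j$ is a contraction from $\cH_\beta$ to
$\cH$. From $v_j\phi_j=\phi_j(v_j-\omega n)$ we get
$$
(K+z)\phi_j=\phi_j(\omega^2+\omega t_j+K),\qquad t_j=z/\omega-2n\cdot v_j .
$$
Hence, for $w\in\cD_\beta$,
\begin{equation}
R\phi_jw=\omega^{-2}\phi_jw-\omega^{-1}R\phi_jt_jw-\omega^{-2}R\phi_jKw .
\label{eq:par}
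\end{equation}
In particular
$\|R\phi_jw\|\le C\kappa^{-1}\|w\|_{\cQ_\beta}+C\kappa^{-2}\|w\|_{\cD_\beta}$.

Given $w\in\cQ_\beta$, split $e^{\beta\langle x\rangle}w$ by the spectral
projection $\mathbf 1(H_0\le\kappa^2)$. This yields $w=w_1+w_2$ with
$$
\|w_1\|_{\cQ_\beta}+\kappa^{-1}\|w_1\|_{\cD_\beta}+\kappa\|w_2\|_{\cH_\beta}
\le C\|w\|_{\cQ_\beta}.
$$
We obtain the first of the bounds
\begin{equation}
\|R\phi_jw\|\le C\kappa^{-1}\|w\|_{\cQ_\beta},\qquad
\|R\phi_jw\|\le C\kappa^{-2}\|w\|_{\cD_\beta},
\label{eq:bds}
\end{equation}
and the second follows on inserting the first into (\ref{eq:par}). Since
$\cD_\beta$ is dense in $\cQ_\beta$, we also have
\begin{equation}
\|R\phi_jw\|=o(\kappa^{-1}),\quad
\mbox{uniformly for $w$ in compact subsets of }\cQ_\beta .
\label{eq:small}
\end{equation}
Applying (\ref{eq:par}) to $s_jw$ gives, with $y_j=(c_j-t_js_j)w\in\cQ_\beta$,
\begin{equation}
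RJ(\omega)w=\sum_j\big[\omega^{-1}\phi_js_jw+R\phi_jy_j
-\omega^{-1}R\phi_jKs_jw\big].
\label{eq:RJ}
\end{equation}
All of this holds equally with $K^*$ in place of $K$.

Each of the two terms of (\ref{eq:S}) has the form
$(J'(\omega')^*\Phi,RJ(\omega)\Psi)$ with $z=\omega$. Unprimed symbols refer
to one photon and primed symbols to the other. Use (\ref{eq:RJ}) with
$w=\Psi$. By (\ref{eq:bds}), $\|R^*J'(\omega')^*\Phi\|=O(\kappa^{-1})$, so
the last term of (\ref{eq:RJ}) contributes $O(\kappa^{-2})$.

The middle term contributes $(R^*J'(\omega')^*\Phi,\phi_jy_j)$, and here we
expand $R^*J'(-\bar\omega')\Phi$ by (\ref{eq:RJ}) as well. The second term of
that expansion has norm $o(\kappa^{-1})$ by (\ref{eq:small}), because the
vectors that occur stay in a bounded subset of a finite dimensional subspace
of $\cQ_\beta$. The third term contributes at most
$C\kappa^{-1}\|R\phi_jy_j\|=O(\kappa^{-2})$. Since $s_i'^*=-s_i'$, we arrive
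at
\begin{multline}
(J'(\omega')^*\Phi,RJ(\omega)\Psi)
=\sum_{i,j}\Big[\frac1\omega\big(\Phi,\phi_i'(c_i'+\omega's_i')\phi_js_j\Psi\big)\\
+\frac1{\omega'}\big(\Phi,\phi_i'\phi_js_i'(c_j-t_js_j)\Psi\big)\Big]
+o(\kappa^{-1}).
\label{eq:exp}
\end{multline}
By (\ref{eq:bds}), the error is also bounded by
$C\kappa^{-1}\|\Phi\|_{\cD_\beta}$.

The terms with $i\ne j$ are $O(\kappa^{-2})\|\Phi\|_{\cD_\beta}$. Indeed, we
can integrate by parts in $x_j$, using
$\phi_j=i\omega^{-1}n\cdot\nabla_{x_j}\phi_j$. We do so twice in the term
containing $s_i's_j\,\omega'/\omega$ and once in the others. The weights of
$\Phi$ and $\Psi$ absorb the growth of $\phi_i'\phi_j$.

In a term with $i=j$ we drop the index. It equals
$(\Phi,e^{-iq_\kappa\cdot x}M\Psi)$, where
$$
M=\frac{\omega'}{\omega}\,s's+\frac1\omega\,(c'-2\omega\,\ve'\cdot n)\,s
+\frac1{\omega'}\big(s'c-s's\,(1-2n\cdot v)\big).
$$
Write $s^{(1)},s^{(2)}$ for the spin matrices of the two photons. We have
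\begin{gather*}
s^{(1)}=-i\sigma\cdot(n_1\times\ve_1)\to-i\sigma\cdot\ve_2,\qquad
s^{(2)}=i\sigma\cdot\ve_1,\\
s^{(2)}s^{(1)}=-s^{(1)}s^{(2)}=i\sigma\cdot n_1,\qquad
\omega_1\,\ve_2\cdot n_1\to\theta,\qquad\ve_1\cdot n_2=0 .
\end{gather*}
Put
$$
\Xi=(\sigma\cdot n_2)(1-2n_2\cdot v)
-2\sum_{l=1,2}(\sigma\cdot\ve_l)(\ve_l\cdot v)=\sigma\cdot(n_2-2v).
$$
According as the unprimed photon is the first or the second one,
$$
M=i\frac{\omega_2}{\omega_1}\,\sigma\cdot n_1
+\frac i\kappa\big(\Xi+2\theta\,\sigma\cdot\ve_2\big)
\qquad\mbox{or}\qquad
M=-i\frac{\omega_1}{\omega_2}\,\sigma\cdot n_1+\frac i\kappa\,\Xi ,
$$
up to $O(\kappa^{-2})$ as operators from $\cD_\beta$ to $\cH_\beta$. Since
$\omega_2/\omega_1-\omega_1/\omega_2=2\nu/\kappa+O(\kappa^{-2})$, the terms
of order one cancel. The sum of the two expressions is
$$
\frac{2i}{\kappa}\,\sigma\cdot(n_2+\nu n_2+\theta\ve_2-2v)+O(\kappa^{-2}).
$$
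Both claims follow.
\end{proof}

\begin{lemma}\label{lem:first}
If $b\perp q$, then $U(b,q)$ is inactive below $k_0$.
\end{lemma}

\begin{proof}
Combine Lemmas \ref{lem:cross} and \ref{lem:limit} with (\ref{eq:Phi}) and
dominated convergence. Since $\xi$ runs through a dense set, all moments of
$$
\nu\mapsto(K+\nu)^{-1}W(n_2,\nu n_2+\theta\ve_2)\Psi
$$
vanish. As $\nu_*$ was arbitrary, this function is regular on $(0,k_0)$. Thus
for real $\nu\in(0,k_0)$,
\begin{equation}
W(n_2,\nu n_2+\theta\ve_2)\Psi=(K+\nu)\,w(\nu,n_2,\ve_2,\theta),
\label{eq:Ww}
\end{equation}
where $w$ is jointly continuous by Lemma \ref{lem:mom}.

Let $|q|>k_0$, and let $b\perp q$ be a unit vector. Use (\ref{eq:Ww}) with
the two choices
$$
\theta=(q^2-\nu^2)^{1/2},\qquad
n_2^\pm=\frac{\nu q}{q^2}\pm\frac{\theta b}{|q|},\qquad
\ve_2^\pm=\frac{q-\nu n_2^\pm}{\theta}.
$$
These are orthogonal unit vectors, and $\nu n_2^\pm+\theta\ve_2^\pm=q$. By
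(\ref{eq:W}),
$$
W(n_2^+,q)-W(n_2^-,q)=\frac{2\theta}{|q|}\,U(b,q).
$$
Hence $U(b,q)\Psi=(K+\nu)\tilde w(\nu)$ with $\tilde w$ continuous on
$(0,k_0)$. By Lemma \ref{lem:ae}, $(K+\nu)^{-1}U(b,q)\Psi$ is regular there.
Since $\Psi\in\cH_\beta$, its moments are real analytic in $q$. They
therefore vanish for all $q\perp b$.
\end{proof}

\subsection{Arbitrary frequencies}

The frequencies obtained so far are limited by the cutoff. A simpler version
of the same argument removes this limitation.

\begin{lemma}\label{lem:all}
Every $U(b,q)$ is inactive below every $a>0$.
\end{lemma}

\begin{proof}
Suppose that $U(b,q)$ is inactive below $a$ whenever $b\perp q$. We show that
every $U(b,q)$ is then inactive below $2a$. In view of Lemma
\ref{lem:first}, this suffices.

Let $U=U(b_1,q)$ with $b_1\perp q$, and let $U'=U(b_2,0)$ with $b_2$
arbitrary. Given a drive and a solution $\Psi$, the functions
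$$
u(\omega)=(K+\omega)^{-1}U\Psi,\qquad u'(\omega)=(K+\omega)^{-1}U'\Psi
$$
are holomorphic on $(\cz\setminus\rz)\cup(0,a)$. For $\zeta\in(0,a)$, append
$(U,\zeta)$ to the drive. The new operator and a new solution are
$$
\tilde K=\begin{pmatrix}K&0\\U&K+\zeta\end{pmatrix},\qquad
\tilde\Psi=\begin{pmatrix}\Psi\\-u(\zeta)\end{pmatrix}.
$$
Since $U'$ is inactive, $(\tilde K+\omega)^{-1}U'\tilde\Psi$ is regular on
$(0,a)$. With $\nu=\zeta+\omega$, its second component is $-G(\nu,\zeta)$,
where
$$
G(\nu,\zeta)=(K+\nu)^{-1}\big[U'u(\zeta)+Uu'(\nu-\zeta)\big].
$$
So $G(\cdot,\zeta)$ is regular on $(\zeta,\zeta+a)$.

Take $\nu_*\in(0,2a)$ and a small disc around it. The moments of
$G(\cdot,\zeta)$ vanish for real $\zeta$ near $\nu_*/2$. By analyticity they
vanish for $\zeta=\nu_*/2+is$, $s>0$. As $s\to\infty$ we have
$\zeta u(\zeta)\to U\Psi$ and $\zeta u'(\nu-\zeta)\to-U'\Psi$, uniformly on
the disc. Hence the moments of $(K+\nu)^{-1}[U',U]\Psi$ vanish. Now
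$[U',U]=2iU(b_2\times b_1,q)$, and the vectors $b_2\times b_1$ span $\rz^3$.
\end{proof}

\subsection{An invariant subspace}

Assume now that $H\psi_1=E_1\psi_1$ with $\psi_1\ne0$. Let $\cV_0=\cz\psi_1$.
Let $\cV_{r+1}$ be the smallest closed subspace that reduces $H$ and contains
$\cV_r$ and all the spaces $U(b,q)\cV_r$.

\begin{lemma}\label{lem:pos}
For every $r$ we have $L\ge0$ on $\cV_r$.
\end{lemma}

\begin{proof}
This is clear for $r=0$. Suppose it holds for $r$. Take operators
$U_0,\dots,U_r$ of the form (\ref{eq:U}), fix $\eta>0$, and put
$P_\eta=\mathbf 1(L\le-\eta)$. Note that $L$ is bounded on the range of
$P_\eta$.

For $I\subset\{0,\dots,r\}$ and distinct times $\tau_i$, $i\in I$, list $I$
as $i_1,\dots,i_m$ with $\tau_{i_1}<\dots<\tau_{i_m}$. Put
$\tau_I^*=\tau_{i_m}$ and
$$
\Theta_I(\tau)=U_{i_m}e^{-(\tau_{i_m}-\tau_{i_{m-1}})L}U_{i_{m-1}}\cdots
e^{-(\tau_{i_2}-\tau_{i_1})L}U_{i_1}\psi_1 .
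$$
Each exponential acts on a vector in $\cV_r$, so $\Theta_I$ is bounded.

For proper subsets $I$ and $\re\nu_i>0$, define $\Psi_\emptyset=\psi_1$ and
\begin{equation}
\Psi_I=(-1)^{|I|}\int_{(-\infty,0)^I}e^{\sum_{i\in I}\nu_i\tau_i}\,
e^{\tau_I^*L}\Theta_I(\tau)\,d\tau\ \in\cV_r .
\label{eq:lap}
\end{equation}
Splitting the integral according to the latest time, we find that
$(L+\nu_I)\Psi_I=-\sum_{i\in I}U_i\Psi_{I\setminus\{i\}}$.

Fix real $\nu_1,\dots,\nu_r>0$ with $\bar\nu:=\nu_1+\dots+\nu_r<\eta$. Then
$\Psi=(\Psi_I)_{I\subset\{1,\dots,r\}}$ is a solution for the drive
$(U_i,\nu_i)_{1\le i\le r}$. For nonreal $\nu_0$ with $\re\nu_0>0$, the
component of $(K+\nu_0)^{-1}U_0\Psi$ with index $\{1,\dots,r\}$ is
$$
(L+\bar\nu+\nu_0)^{-1}S(\nu_0),\qquad
S(\nu_0)=\sum_{j=0}^rU_j\Psi_{\{0,\dots,r\}\setminus\{j\}} .
$$
By Lemma \ref{lem:all} this is holomorphic in the whole half plane
$\re\nu_0>0$. The spectrum of $-(L+\bar\nu)$ on the range of $P_\eta$ is a
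compact subset of that half plane. Integrating around it, we get
\begin{equation}
\frac1{2\pi i}\oint(L+\bar\nu+\nu_0)^{-1}P_\eta S(\nu_0)\,d\nu_0=0 .
\label{eq:cont}
\end{equation}

Insert (\ref{eq:lap}). In the $j$-th term of $S$, call the integration
variables $s_i<0$, $i\ne j$, and put $s_j=0$. The contour integral replaces
$e^{\nu_0s_0}$ by $e^{-s_0(L+\bar\nu)}P_\eta$. Now substitute
$\tau_i=s_i-s_0$. Then $\tau_0=0$, and the $j$-th term becomes an integral
over the region where $\tau_j$ is the latest time. With
$I_0=\{0,\dots,r\}$, equation (\ref{eq:cont}) reads
\begin{equation}
\int_{\rz^r}e^{\nu_1\tau_1+\dots+\nu_r\tau_r}\,
e^{\tau_{I_0}^*L}P_\eta\,\Theta_{I_0}(0,\tau_1,\dots,\tau_r)\,
d\tau_1\cdots d\tau_r=0 .
\label{eq:lap0}
\end{equation}
The integral converges absolutely, because $\tau_{I_0}^*\ge0$ and
$\|e^{\tau L}P_\eta\|\le e^{-\eta\tau}$ for $\tau\ge0$.

Equation (\ref{eq:lap0}) holds for an open set of $(\nu_1,\dots,\nu_r)$. By
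uniqueness of the two--sided Laplace transform, the integrand vanishes almost
everywhere. (For $r=0$ there is no integral.) By continuity it vanishes for
$0<\tau_1<\dots<\tau_r$. Hence
$$
P_\eta\,U_re^{-s_rL}U_{r-1}\cdots e^{-s_1L}U_0\psi_1=0
\qquad\mbox{for all }s_1,\dots,s_r>0 .
$$

A closed subspace of $\cV_r$ that is invariant under the semigroup $e^{-sL}$
reduces $H$. It follows inductively that $\cV_r$ is the closed span of the
vectors $e^{-s_mL}U_{m-1}\cdots e^{-s_1L}U_0\psi_1$ with $0\le m\le r$. Those
with $m<r$ lie in $\cV_{r-1}$. We conclude that $P_\eta U\cV_r=0$ for all
$U$ of the form (\ref{eq:U}). Since $\eta>0$ was arbitrary, $L\ge0$ on
$\cV_{r+1}$.
\end{proof}

Let $\cV$ be the closure of $\bigcup_r\cV_r$. It is nonzero, it reduces $H$,
and $H\ge E_1>E$ on it, so $\cV\ne\cH$. Since $U(b,q)^*=U(b,-q)$, it also
reduces every $U(b,q)$. This contradicts the next lemma, and so $E_1$ is not
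an eigenvalue.

\subsection{Irreducibility}\label{sec:irr}

\begin{lemma}
An orthogonal projection $P$ on $\cH$ that commutes with $H$ and with all
$U(b,q)$ equals $0$ or $1$.
\end{lemma}

\begin{proof}
By Fourier inversion and bounded pointwise limits, $P$ commutes with
$\sum_j(\sigma_j\cdot b)F(x_j)$ for all bounded Borel functions $F$. Let $Q$
run through a partition of $\rz^3$ into cubes with centers $y_Q$, and let
$|b|=1$. For bounded continuous $F$,
$$
\sum_QF(y_Q)\Big(\sum_j(\sigma_j\cdot b)\mathbf 1_Q(x_j)\Big)^2
\longrightarrow\sum_jF(x_j)
$$
strongly as the mesh tends to zero. So $P$ also commutes with
$\sum_jF(x_j)$, first for continuous and then for Borel $F$.

Let $\cO=O_1\times\dots\times O_N$, where the $O_j$ are disjoint open balls.
The subspace of states with one electron in each ball reduces $P$.
Restriction to $\cO$ identifies it with $L^2(\cO;\cz^{2^N}\otimes\cF)$. On
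this space $P$ commutes with all functions of each $x_j$ and with each
$\sigma_j$. Therefore it acts as multiplication by $1\otimes P(x)$, where
$P(x)$ is a projection on $\cF$.

Let $\cD_\cO$ consist of the vectors of $\cD$ with compact support in $\cO$.
It is invariant under $P$, $x_j$, $\sigma_j$ and $e^{itH_f}$. On $\cD_\cO$
the projection $P$ commutes with $H$ and $V$. It thus commutes with
$v_j=\frac i2[H,x_j]$ and, in the sense of forms, with $v_j^2$. Consequently
it commutes with $H_f+\sqrt\alpha\sum_j\sigma_j\cdot B(x_j)$. Averaging over
spin rotations shows that it commutes with $H_f$. Since $\cD_\cO$ is a core
for $H_f$, it commutes with $e^{itH_f}$.

It follows that $P$ commutes on $\cD_\cO$ with
$p_j+\sqrt\alpha A(t,x_j)$, where $A(t,y)=e^{itH_f}A(y)e^{-itH_f}$. By the
Riemann--Lebesgue lemma, the matrix elements of $A(t,x_j)$ tend to zero as
$t\to\infty$. Hence $P$ commutes separately with $p_j$ and with $A(t,x_j)$.
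The first fact shows that $P(x)$ equals a constant $P_\cO$ on $\cO$. The
second shows that $P_\cO$ commutes on $D(H_f)$ with $A(t,y)$ for $y\in O_1$.
Because $\tilde\chi$ has compact support, $A(t,y)$ is analytic in $y$, and so
this holds for all $y\in\rz^3$. As $D(H_f)$ is a core for each component of
$A(t,y)$, the projection $P_\cO$ commutes with the corresponding Weyl
operators.

The real span of the one--photon functions
$\gamma(k)\,(b\cdot\mathbf e_\mu(k))\,e^{it|k|-ik\cdot y}$ is dense. Indeed,
suppose that the real part of the scalar product of $f$ with each of them
vanishes. The scalar product and its conjugate have frequencies in $t$ of
opposite signs, so the scalar product itself vanishes. By varying $y$ and
$b$ we get $\gamma f=0$, that is, $f=0$. Irreducibility of the Fock
representation now gives $P_\cO\in\{0,1\}$.

The sets $\cO$ cover the set of configurations with distinct $x_j$, which is
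connected and has full measure. So $P=0$ or $P=1$.
\end{proof}

\subsection{The singular continuous spectrum}\label{sec:sc}

Let $\Pi$ be the projection onto the singular subspace of $H$ (pure point
and singular continuous) with energies at most $E_1$. Since
$E_1\in(E,\Sigma)$ is arbitrary, the following lemma completes the proof of
Theorem \ref{thm}.

\begin{lemma}
The projection $\Pi$ has finite rank.
\end{lemma}

\begin{proof}
By (\ref{eq:Gr}) and Lemma \ref{lem:decay}, $\Pi$ is bounded from $\cH$ to
$\cD_\beta$. For $0<\pm\im\omega<\beta$ define
$$
Y(\omega)=Y(\omega;n,\ve)
=-i\int_0^{\pm\infty}e^{it(H+\omega)}J(\omega;n,\ve)\,\Pi e^{-itH}\,dt .
$$
This is holomorphic in $\omega$ and norm continuous in $(n,\ve)$. For
bounded $\omega$ with $|\im\omega|\le\delta$, and $|\ve|\le1$,
\begin{equation}
\|Y(\omega)\|\le\frac C{|\im\omega|},\qquad
\|Y(\omega)\|\le\frac{C|\omega|}{|\im\omega|}.
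\label{eq:Y}
\end{equation}
The first bound is immediate. For the second, put $X=\ve\cdot\sum_jx_j$. Then
$J(0)=i[H,X]$, so
$$
J(\omega)\Pi=\big(i[H,X]+i\omega X\big)\Pi+O(|\omega|).
$$
The first term on the right gives a total derivative in $t$ and contributes
the bounded operator $iX\Pi$.

We claim that $Y$ is regular on $\Omega=\{\omega>0:\tilde\chi(\omega)\ne0\}$.
Let $f\in C_c^\infty(\Omega)$, let $\ve(n)$ be a continuous tangent field on
the unit sphere, and put
$$
\mathfrak a(t)=\iint f(\omega)e^{it\omega}\,\hat a(\omega n,\ve(n))\,d\omega\,dn .
$$
By (\ref{eq:comm}),
$$
\frac d{dt}\,e^{itH}\mathfrak a(t)\Pi e^{-itH}
=-ie^{itH}\iint f(\omega)e^{it\omega}J(\omega;n,\ve(n))\,d\omega\,dn\;\Pi e^{-itH}.
$$
Integration by parts in $\omega$ shows that the right side is $O(t^{-2})$ in
norm. The same bound holds uniformly if $J(\omega)$ is replaced by
$J(\omega\pm i\eta)$ with $\eta$ small. Hence the norm limits
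$\mathfrak a_\pm=\lim_{t\to\pm\infty}e^{itH}\mathfrak a(t)\Pi e^{-itH}$
exist, and
\begin{equation}
\mathfrak a_\pm=\mathfrak a(0)\Pi+\lim_{\eta\downarrow0}
\iint f(\omega)\,Y(\omega\pm i\eta;n,\ve(n))\,d\omega\,dn .
\label{eq:apm}
\end{equation}

Plancherel's theorem gives
$\int\|\mathfrak a(s)w\|^2ds\le C\|H_f^{1/2}w\|^2$. For $u=\Pi u$ we have
$$
\|\mathfrak a_\pm e^{-isH}u\|
=\lim_{t\to\pm\infty}\|\mathfrak a(t-s)e^{-itH}u\| .
$$
By Fatou's lemma this function of $s$ is square integrable. But each matrix
element $(w,\mathfrak a_\pm e^{-isH}u)$ is the Fourier transform of a singular
measure, and such a transform is square integrable only if it vanishes. So
$\mathfrak a_\pm=0$.

By (\ref{eq:apm}), the two boundary values of
$\int Y(\omega;n,\ve(n))\,dn$ agree as distributions on $\Omega$. By the
edge--of--the--wedge theorem in one variable, this function is regular on
$\Omega$. Since $\ve(n)$ is arbitrary and the moments of
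$Y(\cdot\,;n,\ve)$ are continuous in $(n,\ve)$, these moments vanish for
every $(n,\ve)$. This proves the claim. Equation (\ref{eq:apm}) now says
that, for every $u=\Pi u$ and almost every $k$,
$$
a_\mu(k)u=Z_\mu(k)u,\qquad
Z_\mu(k)=-\gamma(k)\,Y\big(|k|;k/|k|,\mathbf e_\mu(k)\big).
$$

We estimate $Z$ by Lemma \ref{lem:mom} with $d=1$. The second bound in
(\ref{eq:Y}), on discs of radius $\omega/2$, gives $\|Y(\omega)\|\le C$ for
small $\omega>0$. For the remaining $\omega\in\Omega$, the first bound gives
$\|Y(\omega)\|\le C/{\rm dist}(\omega,\rz\setminus\Omega)$. This is
compensated by the Lipschitz continuity of $\tilde\chi$. Therefore
$\|Z_\mu(k)\|\le C|k|^{-1/2}$. As $Y$ is norm continuous and $\tilde\chi$ has
compact support, $Z$ is a square integrable operator valued function in the
sense of Bochner.

In particular, the expected photon number is bounded on the unit ball
$\mathcal B$ of the range of $\Pi$. Given $\epsilon>0$, approximate $Z$
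within $\epsilon$ in $L^2$ by a finite sum $\sum_lf_lZ_l$, with one--photon
functions $f_l$ and bounded operators $Z_l$. Let $\pi$ be the projection onto
the span of the $f_l$. Then for $u\in\mathcal B$,
$$
\|(1-\Gamma(\pi))u\|^2\le(u,d\Gamma(1-\pi)u)\le\epsilon^2 .
$$
Thus there is a finite rank projection $P'$ on $\cF$ with
$\|(1-P')u\|\le2\epsilon$ on $\mathcal B$. Since $\mathcal B$ is bounded in
$\cD_\beta$, Rellich's theorem shows that $P'\mathcal B$ is precompact. Hence
$\mathcal B$ is precompact, and $\Pi$ has finite rank.
\end{proof}

\end{document}
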